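\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\WP}{\omega_{\mathrm{WP}}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Optimal exponential rate for scalar curvature]{The optimal exponential rate of convergence of scalar curvature along immortal K\"ahler--Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

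\begin{abstract}
Let $X$ be a compact K\"ahler manifold with semiample canonical bundle and Kodaira dimension $m\ge1$. We prove that along the normalized K\"ahler--Ricci flow,
$|R+m|\le C(1+t)^6e^{-t}$ on all of $X$, including the singular fibres of the Iitaka fibration. The exponential rate is optimal on every such $X$. The same exponential rate holds for the K\"ahler potential and the Ricci potential in $C^0(X)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X^n,\om_0)$ be a compact K\"ahler manifold with $K_X$ semiample and Kodaira dimension $1\le m\le n$. Let $f:X\to Y$ be the Iitaka fibration onto the canonical model, and let $\om=\om(t)$, $t\geq 0$, solve
\begin{equation}\label{flow}
\partial_t\om=-\Ric(\om)-\om,\qquad \om(0)=\om_0 .
\end{equation}
Write $R=\tr_\om\Ric(\om)$ for the scalar curvature.

\subsection*{Previous results}
Song and Tian \cite{ST2} proved that $R$ is uniformly bounded; the case $m=n$ is due to Z.~Zhang \cite{Z}. For $m<n$, Jian \cite{J} proved that $R\to-m$ locally uniformly away from the singular fibres. If there are no singular fibres, he obtained $|R+m|\le Ce^{-\eta t}$ for some $\eta>0$. Hein, Lee and Tosatti \cite{HLT} proved convergence of the Ricci curvature away from the singular fibres, and Kong \cite{K} obtained derivative bounds there.

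The best global result I know is that of L.~Zhang and Z.~L.~Zhang \cite{ZZ}. They prove that $\|R+m\|_{C^0(X)}\to0$. They give no rate when $m<n$. When $m=n$ they prove
\[
-Ce^{-t}\le R+n\le C(1+t)^{-1}.
\]

\subsection*{New results}
Let $\vp$ be the K\"ahler potential of the flow and $v$ the potential of the Song--Tian canonical metric $\om_B$; both are defined in Section~\ref{s:setup}. Where $f$ is a submersion, let $\Pi$ be the $(1,1)$-form that equals $\om$ on the $\om$-orthogonal complement of the fibres and has the fibre directions as its kernel. If $m=n$, then $\Pi=\om$.

\begin{theorem}\label{main}
There is a constant $C=C(X,\om_0)$ with the following properties.
\begin{enumerate}
\item[(a)] For all $t\ge0$,
\[
\|R(t)+m\|_{C^0(X)}\le C(1+t)^6e^{-t}.
\]
\item[(b)] For all $t\ge0$,
\[
\|\vp-v\|_{C^0(X)}\le C(1+t)^2e^{-t},\qquad
\|\dot\vp+\vp-v\|_{C^0(X)}\le C(1+t)^4e^{-t}.
\]
\item[(c)] For every $x_0\in X$ and $t_0\ge1$, the conjugate heat kernel measures $\nu_t$ based at $(x_0,t_0)$ satisfy
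\[
\int_{t_0-1/2}^{t_0}\int_X|\Ric+\Pi|^2\,d\nu_t\,dt\le Ct_0^6e^{-t_0}.
\]
\end{enumerate}
\end{theorem}

For the unnormalized flow with time parameter $s$, part (a) reads
\[
|(1+s)R+m|\le C(1+s)^{-1}\log^6(2+s).
\]
I do not claim that the power $6$ is optimal, but the exponential rate is.

\begin{proposition}\label{sharp}
Fix $X$ and $\om_0$ as above. For all but one value of $c>0$, the flow starting at $c\,\om_0$ satisfies $\liminf_{t\to\infty}e^t\|R+m\|_{C^0(X)}>0$.
\end{proposition}

\begin{proof}
Put $a_j=(2\pi c_1(K_X))^j\cdot[c\,\om_0]^{n-j}$. This is positive for $j\le m$ and zero for $j>m$, so
\[
\int_X\om^n=\sum_{j\le m}\binom nj a_j(1-e^{-t})^je^{-(n-j)t}.
\]
The average of $R+n$ is $-\frac d{dt}\log\int_X\om^n$. Hence the average of $R+m$ is
\[
m\Big(\frac{a_{m-1}}{(n-m+1)a_m}-1\Big)e^{-t}+O(e^{-2t}).
\]
The ratio $a_{m-1}/a_m$ is a positive multiple of $c$.
\end{proof}

\subsection*{Method}
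Sections~\ref{s:fibres} and~\ref{s:pot} prove the estimate for $\vp-v$, using barriers built from logarithmic bounds on the degenerating fibres. Sections~\ref{s:tools} and~\ref{s:key} show that a bound $|\dot\vp+\vp-v|\le\delta$ implies $|R+m|\le Ct^2\delta$. The gradient estimate alone gives only $C\delta^{1/2}$. To remove this loss we replace the singular form $\om_B$ by a smooth closed $2$-form that agrees with it outside a set of measure $O(\delta)$. This is done by cutting off Bergman approximations scale by scale, in the spirit of Lipschitz truncation.

The deepest input is the Bergman kernel estimate on $Y$ from the preprint of Lee, Tosatti and J.~Zhang \cite{LTZ}. It is also used in \cite{ZZ}.

\section{Notation and quoted results}\label{s:setup}

Taking the product with a flat elliptic curve does not change $m$, $R$ or the other quantities in Theorem~\ref{main}. So we assume $r:=n-m\ge1$.

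We write
\[
\ep=e^{-t},\quad dd^c=i\partial\bar\partial,\quad \tr=\tr_\om,\quad \Delta=\tr dd^c,\quad \Box=\partial_t-\Delta .
\]
Norms are taken with respect to $\om$ unless indicated otherwise, and pullbacks are omitted. Constants $C,c>0$ depend only on $(X,\om_0)$ and the choices fixed in this section.

Let $L$ be very ample on $Y$ with $f^*L=\ell K_X$. Let $\pi:Y\to\mathbb P^m$ be a finite linear projection, and put
\[
F=\pi\circ f,\qquad \chi=\ell^{-1}F^*\om_\FS,\qquad \om_\FS=dd^c\log|Z|^2 .
\]
Choose a nonzero homogeneous polynomial $\sigma$ on $\mathbb P^m$, divisible by $Z_0$, such that over $\{\sigma\ne0\}$ the variety $Y$ is smooth, $\pi$ is unramified and $f$ is a submersion. Let $Y^\circ$ and $X^\circ$ be the preimages of $\{\sigma\neq0\}$. After scaling $\sigma$,
\[
\la:=-\log|\sigma|^2_\FS\ge1,\qquad dd^c\la=a\chi\ \text{ on }Y^\circ,\qquad a=\ell\deg\sigma .
\]

Let $\Omega$ be a smooth volume form with $dd^c\log\Omega=\chi$, and put $\hat\om=(1-\ep)\chi+\ep\om_0$. Then $\om=\hat\om+dd^c\vp$, where
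\[
u:=\dot\vp+\vp=\log\frac{\om^n}{\ep^r\Omega},\qquad \vp(0)=0 .
\]
Put $\beta=-\Ric(\om)=\chi+dd^cu$ and $q=-(R+m)$. The standard evolution equations are
\begin{equation}\label{evol}
\begin{gathered}
\partial_tu=q,\qquad \Box u=\tr\chi-m,\qquad \Box q=-|\Ric|^2-R,\\
\Box\dot\vp=r-\ep\tr\om_0+\ep\tr\chi-\dot\vp .
\end{gathered}
\end{equation}
One usually defines $\chi$ by an embedding of $Y$. That choice dominates a multiple of ours. Passing between the two changes $\vp-v$ by $O(\ep)$ and leaves $u-v$ unchanged.

For $y\in Y^\circ$ the fibre $X_y$ is connected, and $V=\int_{X_y}\om_0^r$ is independent of $y$. Let $\om_y$ be the Ricci-flat metric in $[\om_0|_{X_y}]$, and put $\mu_y=\om_y^r/V$. Let $\om_S=\om_0+dd^c\rho$ be the smooth form on $X^\circ$ that restricts to $\om_y$ on each fibre, normalized by
\begin{equation}\label{norm}
\sum_{j=0}^r\int_{X_y}\rho\,\om_0^j\wedge\om_y^{r-j}=0 .
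\end{equation}

We use the following results.

\smallskip
\noindent\textbf{(K1)} \cite{ST1,ST2} On $X\times[0,\infty)$ we have $|\vp|+|\dot\vp|+|R|+\tr\chi\le C$.

\smallskip
\noindent\textbf{(K2)} \cite{ST1} There is a continuous $\chi$-psh function $v$ on $Y$, smooth on $Y^\circ$, such that $\om_B=\chi+dd^cv$ is K\"ahler on $Y^\circ$ and
\[
\tbinom nm\om_B^m\wedge\om_S^r=e^v\Omega .
\]
By \cite[Theorem 3.1]{LTZ}, $v$ is H\"older continuous for the Fubini--Study distance on $Y$, hence also on $(X,\om_0)$.

\smallskip
\noindent\textbf{(K3)} \cite[Theorem 3.2]{LTZ} Give $L$ the metric $e^{-\ell v}\pi^*h_\FS$. For $\ell\mid k$, let $(s_i)$ be an orthonormal basis of $H^0(Y,L^{k/\ell})$ with respect to the measure $(k\om_B)^m$, and put $P_k=\sum|s_i|^2$. There are $A_0$ and a multiple $k_0\ge2$ of $\ell$ such that
\[
A_0^{-1}\le P_k\le A_0\quad\text{on $Y$, for all positive multiples $k$ of $k_0$.}
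\]

\noindent\textbf{(K4)} (Ko\l odziej's estimate, in the form \cite[Theorem A]{DGG}.) Let $(Z,\om_Z)$ be compact K\"ahler of dimension $p$ and volume $V_Z$. Let $\mu$ be a probability measure with $\int e^{-\alpha(\psi-\sup\psi)}d\mu\le A$ for all $\om_Z$-psh $\psi$. If $(\om_Z+dd^c\xi)^p=V_ZG\mu$ with $\xi$ an $\om_Z$-psh function and $\|G\|_{L^2(\mu)}\le A$, then $\osc\xi\le C(p,\alpha,A)$.

\smallskip
\noindent\textbf{(K5)} \cite[Theorem 3.2]{BM} On a compact Ricci-flat manifold, $\Delta h\ge-1$ implies that $\sup h$ exceeds the mean of $h$ by at most $C\operatorname{diam}^2$. Here $C$ depends only on the dimension.

\smallskip
\noindent\textbf{(K6)} \cite[Theorem 7.1 and Proposition 5.2]{Ba} Let $g(s)$ be a Ricci flow on a compact manifold of real dimension $2n$, with scalar curvature at least $-A/\varsigma$ on $[s,s+\varsigma]$. Then the heat kernel between times $s$ and $s+\varsigma$ is at most $C(n,A)\varsigma^{-n}e^{-\boldsymbol\mu(g(s),\varsigma)}$, where $\boldsymbol\mu$ is Perelman's entropy.

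\smallskip
We also use Yau's theorem, Perelman's monotonicity formulas \cite{P}, and Skoda's uniform exponential integrability for compact families of psh functions.

\section{Logarithmic estimates on the fibres}\label{s:fibres}

For polarized one-parameter degenerations, estimates of the following kind are due to Li \cite{Li} and Li--Tosatti \cite{LT}. We need them for K\"ahler fibres over a base of any dimension.

Let $y_i=Z_i/Z_0$ and $dy=dy_1\wedge\dots\wedge dy_m$. The form $F^*dy$ is meromorphic on $X$, and it is holomorphic and nowhere zero on $X^\circ$. By the Nullstellensatz and compactness,
\begin{equation}\label{loj}
|y_i|\le e^{C\la},\qquad e^{-C\la}\le|F^*dy|_{\om_0}\le e^{C\la}.
\end{equation}
Define $I$ on $Y^\circ$ by $f_*\Omega=I\,i^{m^2}dy\wedge d\bar y$. Since $\chi$ vanishes on the fibres, $\Omega=I\mu_y\wedge i^{m^2}dy\wedge d\bar y$. Thus
\begin{equation}\label{I}
|\log I|\le C\la,\qquad \mu_y\le e^{C\la}\om_0^r .
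\end{equation}
The Weil--Petersson form is $\WP=\chi-dd^c\log I$. By (K2), $\Ric(\om_B)=-\om_B+\WP$.

\begin{lemma}\label{skoda}
There is $\alpha>0$ such that, for all $y\in Y^\circ$ and all $\om_0|_{X_y}$-psh functions $\psi$ with $\sup\psi=0$,
\[
\int_{X_y}e^{-\alpha\psi/\la(y)}\,d\mu_y\le C .
\]
\end{lemma}

\begin{proof}
By regularization we may assume that $\psi$ is smooth. Write $\la=\la(y)$ and $s=e^{-N\la}$, with $N$ a large constant. Let $\mathbb B_j\subset\mathbb C^r$ be the ball of radius $j$, with Euclidean form $\om_E$.

By \eqref{loj}, Cauchy's estimates and the implicit function theorem, each $x\in X_y$ has a holomorphic chart $j_x:\mathbb B_4\to X_y$ with
\[
j_x(0)=x,\qquad cs^2\om_E\le j_x^*\om_0\le Cs^2\om_E .
\]
Take coordinates $z$ on $X$ centred at $x$, of uniform size. Let $G_x$ be a small fixed multiple of $\log(|z|^2+s^2)$, multiplied by a fixed cutoff. Then $\om_x=\om_0+dd^cG_x$ is K\"ahler, $|G_x|\le C\la$, and $j_x^*\om_x\ge c\,\om_E$.

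\emph{Local estimate.} If $h$ is convex and $0\le h'\le1$, then
\[
\om_0+dd^ch(\psi)\ge h''(\psi)\,i\partial\psi\wedge\bar\partial\psi\ge0 .
\]
Let $a_x$ be a median of $\psi\circ j_x$ on $\mathbb B_4$. Given $b>0$, choose $h$ with $h''=1/(4b)$ on $[a_x-b,a_x+b]$. Wedge with $\om_x^{r-1}$ and integrate over $X_y$. The left side gives $V$, so in the chart
\[
\int_{\mathbb B_4\cap\{|\psi-a_x|\le b\}}|\nabla\psi|_E^2\le Cb .
\]
Apply the Sobolev--Poincar\'e inequality to the truncation of $\psi-a_x$ at $\pm b$. For some $p>2$ it gives $|\{|\psi-a_x|\ge b\}|\le Cb^{-p/2}$. Hence $\psi\circ j_x-a_x$ is bounded in $L^1(\mathbb B_4)$. It is also $C\om_E$-psh. The sub-mean inequality and Skoda's theorem give
\begin{equation}\label{local}
\sup_{\mathbb B_1}\psi\circ j_x\le a_x+C,\qquad \int_{\mathbb B_1}e^{\alpha|\psi\circ j_x-a_x|}\le C .
\end{equation}
If $x'$ is close to $x$, then $j_x(\mathbb B_1)\cap j_{x'}(\mathbb B_1)$ has volume at least $cs^{2r}$, so $|a_x-a_{x'}|\le C$. As $X_y$ is connected, the set $\{a_x\}\subset\mathbb R$ has no gap longer than $C$.

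\emph{Global estimate.} Fix a smooth $0\le g\le1$, supported in $(-1,1)$, with $g=1$ on $[-\frac12,\frac12]$. Write $g=C(h_1-h_2)$ with $h_i$ convex and $0\le h_i'\le1$. For $W>0$ put $g_x=g((\psi-a_x)/W)$. Then
\[
g_x=CW^{-1}(\psi_1-\psi_2),\qquad \psi_i=Wh_i((\psi-a_x)/W),
\]
and both $\psi_i$ are $\om_0$-psh. Integrating by parts,
\[
\Big|\int_{X_y}g_x(\om_x^r-\om_0^r)\Big|
=\frac CW\Big|\int_{X_y}G_x\,dd^c(\psi_1-\psi_2)\wedge\sum_{j=0}^{r-1}\om_x^j\wedge\om_0^{r-1-j}\Big|\le\frac{C\la}W .
\]
By \eqref{local}, $\int g_x\om_x^r\ge c$ once $W\ge C$. Take $W$ to be a large multiple of $\la$. Then each set $\{|\psi-a_x|<W\}$ has $\om_0^r$-measure at least $c/2$. So at most $2V/c$ of the numbers $a_x$ can be pairwise $2W$-separated. Since there are no long gaps, $\sup a_x-\inf a_x\le C\la$.

At a maximum point of $\psi$, \eqref{local} gives $a_x\ge-C$. Hence $a_x\ge-C\la$ for all $x$. Cover $X_y$ by at most $Cs^{-2r}$ sets $j_x(\mathbb B_1)$. Then \eqref{local} and \eqref{I} give $\int e^{-\alpha\psi}d\mu_y\le e^{C\la}$. Since $\la\geq1$, Jensen's inequality finishes the proof.
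\end{proof}

Split $TX^\circ$ into the fibre directions and their $\om_S$-orthogonal complement. Then $\om_S=\om_y\oplus\kappa$, where at each point of $X_y$ the form $\kappa$ is a Hermitian form on $T_yY$. By \eqref{norm},
\begin{equation}\label{Theta}
(r+1)\int_{X_y}\kappa\,d\mu_y=V^{-1}f_*(\om_S^{r+1})=V^{-1}f_*(\om_0^{r+1})=:\Theta\ge0 .
\end{equation}

\begin{proposition}\label{fibre}
There is a constant $C_0$ such that, over $Y^\circ$:
\begin{enumerate}
\item[(i)] $|\rho|\le C_0\la$;
\item[(ii)] if $\Delta_{\om_y}h\ge-1$ on $X_y$, then $h\le\int h\,d\mu_y+C_0\la$;
\item[(iii)] $\WP\ge0$ and $\kappa\ge-C_0\la\WP$; hence $\om_S+C_0\la\WP\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply (K4) to $\la^{-1}\om_0|_{X_y}$, using Lemma~\ref{skoda}. Any $\om_0|_{X_y}$-potential whose volume form is at most $2^r\om_y^r$ then has oscillation at most $C\la$. By \eqref{norm}, $\rho$ vanishes somewhere on each fibre. This proves (i).

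Put $\varrho=2^{-r-4}\operatorname{diam}(X_y,\om_y)$. There are $2^{r+2}$ disjoint balls of radius $2\varrho$. One of them, $B(x,2\varrho)$, has $\mu_y$-measure at most $2^{-r-2}$. Choose a smooth function $0<G\le2^r$ with $\int G\,d\mu_y=1$ and $G=2^r$ on $B(x,\varrho)$. Solve $(\om_y+dd^c\xi)^r=G\om_y^r$.

The first paragraph, applied to $\rho$ and $\rho+\xi$, gives $\osc\xi\le C\la$. The arithmetic--geometric mean inequality gives $\Delta_{\om_y}\xi\ge r$ on $B(x,\varrho)$. By Laplacian comparison, $\xi-c\,d(x,\cdot)^2$ is subharmonic on this ball, so $\osc\xi\ge c\varrho^2$. Thus $\operatorname{diam}(X_y,\om_y)^2\le C\la$, and (ii) follows from (K5).

For (iii) we follow Braun, Choi and Schumacher \cite{BCS}. Restrict to a disc in the base with coordinate $w$, and let $U$ be a local potential of $\om_S$. In fibre coordinates $z^i$,
\[
\kappa_{w\bar w}=U_{w\bar w}-U_{w\bar j}U^{\bar ji}U_{i\bar w},\qquad dd^c\log\det(U_{i\bar j})=\WP .
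\]
After a linear change of coordinates, $U_{i\bar j}=\delta_{ij}$ and $U_{w\bar j}=0$ at a given point. Differentiating both identities there gives
\[
\Delta_{\om_y}\kappa_{w\bar w}=(\WP)_{w\bar w}-\sum|U_{w\bar i\bar j}|^2\le(\WP)_{w\bar w}.
\]
The right side is constant on the fibre. Integration gives $\WP\ge0$. Now apply (ii) to a multiple of $-\kappa_{w\bar w}$ and use \eqref{Theta}.
\end{proof}

\section{Convergence of the potential}\label{s:pot}

\begin{proposition}\label{pot}
$\|\vp-v\|_{C^0(X)}\le C(1+t)^2e^{-t}$.
\end{proposition}

\begin{proof}
The current $V^{-1}F_*(\om_0^{r+1})$ on $\mathbb P^m$ is closed and positive of type $(1,1)$, and it is smooth on $\{\sigma\ne0\}$. Its pullback to $Y^\circ$ dominates $\Theta$. Hence
\[
\Theta\le a'\chi+dd^c\theta\quad\text{on }Y^\circ ,
\]
where $a'\geq0$ and $\theta\le0$ is quasi-psh on $\mathbb P^m$ and smooth on $\{\sigma\neq0\}$.

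Fix $T>0$ and define $\La\geq1$ by
\[
\La^2=1+\max_{0\le t\le T}e^t\|\vp-v\|_{C^0(X)} .
\]
All constants $C$ and $C_i$ below are independent of $T$. We first show that on $X^\circ\times[0,T]$,
\begin{equation}\label{sing}
-C\ep\La(\la+t)\le\vp-v\le C\ep\La(\la+t)-\ep\theta .
\end{equation}

\emph{Step 1: barriers.} Put $C_1=rC_0$. By \eqref{I} we can choose $C_2>0$ with $C_1\log I+C_2\la\ge(1+C_0)\la$. Set
\begin{gather*}
A=(1+a'+C_1+aC_2)\La,\qquad
A'=A\Big(2m+\sup|v|+2\sup_{X\times[0,\infty)}|\vp-v|\Big),\\
p=\La(C_1\log I+C_2\la)+A'(1+t),\\
\psi^-=(1-A\ep)v+\ep(\rho-p),\qquad \psi^+=(1+A\ep)v+\ep(p-\theta).
\end{gather*}
Then
\[
dd^cp=(C_1+aC_2)\La\chi-C_1\La\WP,\qquad (\partial_t+1)\psi^\pm=v\pm A'\ep .
\]
Define $t_1$ by $Ae^{-t_1}=\frac12$. For $t\le t_1$, \eqref{sing} follows from (K1). Where $\la\ge\La$, it follows from the definition of $\La$. It remains to treat the compact set $\mathcal Q=\{\la\le\La\}\times[t_1,T]$.

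Put $\underline\vp(y)=\int_{X_y}(\vp-\ep\rho)\,d\mu_y$. Since $p\ge\La\la+C_0\la+A'$, we have
\[
\psi^-\le\vp,\qquad\underline\vp\le\psi^+\qquad\text{where $\la=\La$ or $t=t_1$.}
\]

\emph{Step 2: the lower bound.} On $\mathcal Q$,
\[
\hat\om+dd^c\psi^-\ge(1-A\ep)\om_B+\ep(\om_S+C_1\La\WP).
\]
Both terms on the right are semipositive, by Proposition~\ref{fibre}. By (K2), the $n$-th power of their sum is at least $(1-A\ep)^m\ep^re^v\Omega$.

At a negative minimum of $\vp-\psi^-$ on $\mathcal Q$ we would therefore have $u\ge v-2mA\ep$. We would also have $u<(\partial_t+1)\psi^-=v-A'\ep$. This is impossible, so $\vp\ge\psi^-$ on $\mathcal Q$.

\emph{Step 3: the upper bound.} Let $\om_H$ be the restriction of $\om$ to the $\om_S$-horizontal spaces, and let $\om_V=\om|_{X_y}$. Computing $V^{-1}f_*(\om\wedge\om_S^r)$ in two ways gives
\[
(1-\ep)\chi+\ep\Theta+dd^c\underline\vp=\int_{X_y}\big(\om_H+(\tr_{\om_y}\om_V)\kappa\big)d\mu_y .
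\]
We have $\int\tr_{\om_y}\om_V\,d\mu_y=r\ep$. So Proposition~\ref{fibre}(iii) gives, on $\mathcal Q$,
\[
\eta:=(1-\ep)\chi+\ep\Theta+\ep C_1\La\WP+dd^c\underline\vp\ \ge\int_{X_y}\om_H\,d\mu_y>0 .
\]
The determinant of a positive Hermitian matrix is at most the product of the determinants of its diagonal blocks. Thus
\[
\log\frac{\om_H^m}{\om_B^m}\ge u-v-\log\frac{\om_V^r}{(\ep\om_y)^r}.
\]
By Jensen's inequality, the last logarithm has nonpositive $\mu_y$-average. The average of $u$ is $(\partial_t+1)\underline\vp$. Concavity of $\log\det$ now gives
\[
(\partial_t+1)\underline\vp\le v+\log(\eta^m/\om_B^m).
\]
At a positive maximum of $\underline\vp-\psi^+$ on $\mathcal Q$, the choice of $A$ gives $\eta\le(1+A\ep)\om_B$. Then
\[
v+A'\ep<(\partial_t+1)\underline\vp\le v+mA\ep,
\]
which is impossible. So $\underline\vp\le\psi^+$ on $\mathcal Q$.

Since $\Delta_{\om_y}(\vp-\ep\rho)\ge-r\ep$, Proposition~\ref{fibre} gives $\vp\le\underline\vp+C\ep\la$. This proves \eqref{sing}.

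\emph{Step 4: crossing the singular fibres.} By Skoda's theorem, $e^{2\alpha(\la-\theta)}$ is integrable on $X$ for some $\alpha>0$.

Fix $x\in X$ and average the upper bound in \eqref{sing} over a coordinate ball of radius $ce^{-Nt}$ about $x$, with $N$ a large constant. The function $\vp$ is $C\om_0$-psh and $v$ is H\"older continuous. So $(\vp-v)(x)$ exceeds the average of $\vp-v$ by at most $C\ep$. By Jensen's inequality, the average of $\la-\theta$ is at most $C(1+t)$. Hence
\[
\vp-v\le C\ep\La(1+t)\quad\text{on }X\times[0,T].
\]

For the lower bound, fix $t$ and let $G=(e^{-\la}+e^{-N(1+t)})^{-\alpha}$. This function is smooth on $X$. It satisfies $G\ge c$ and $\|G\|_{L^2(\Omega)}\le C$, independently of $N$ and $t$. Solve
\[
(\hat\om+dd^c\xi)^n=c_tG\Omega,\qquad\sup\xi=0 .
\]
Here $c_t\ge c\ep^r$. Since $\hat\om\le C\om_0$, (K4) gives $|\xi|\le C$.

Let $x$ be a minimum point of $\vp-\ep\xi-(1-\ep)^2v$. Up to a constant, $\vp-\ep\xi$ touches $(1-\ep)^2v$ from above at $x$. As $v$ is $\chi$-psh, $(1-\ep)^2\chi+dd^c(\vp-\ep\xi)\ge0$ at $x$. It follows that $\om\ge\ep(\hat\om+dd^c\xi)$ at $x$. Taking determinants and using (K1), we get $G(x)\le Ce^{nt}$.

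If $N$ is a large constant, this forces $\la(x)\le N(1+t)$. Applying \eqref{sing} at $x$ gives $\vp-v\ge-C\ep\La(1+t)$ on all of $X$.

We have shown that $\La^2\le1+C\La(1+T)$. Hence $\La^2\le C(1+T)^2$.
\end{proof}

For $t\ge1$ and $0<s\le1$,
\[
\int_{t-s}^te^{t'-t}(u-v)(t')\,dt'=(\vp-v)(t)-e^{-s}(\vp-v)(t-s).
\]
Since $\partial_tu=q$, Proposition~\ref{pot} yields
\begin{equation}\label{interp}
\|u(t)-v\|_{C^0(X)}\le Cs^{-1}t^2e^{-t}+s\sup_{X\times[t-1,t]}|q| .
\end{equation}
As $q$ is bounded, $u\to v$ uniformly on $X$.

\section{Bergman approximations and the heat kernel}\label{s:tools}

For $k$ a positive multiple of $k_0$, put
\[
v_k=v+k^{-1}\log P_k,\qquad\chi_k=\chi+dd^cv_k,\qquad u_k=u-v_k,\qquad T_k=\tr\chi_k .
\]
The function $v_k$ is smooth on $X$, and $|v_k-v|\le C/k$ by (K3). Also $\chi_k=k^{-1}\Phi_k^*\om_\FS$, where $\Phi_k$ is the map to projective space given by the basis $(s_i)$. We have
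\[
\Box u_k=T_k-m,\qquad\beta=\chi_k+dd^cu_k .
\]

The next lemma is the estimate of Song and Tian \cite{ST2}, applied at time scale $1/k$. It is uniform because the curvature bound of projective space does not depend on its dimension.

\begin{lemma}\label{small}
Suppose $|u-v|\le2/k$ on $X\times[t_0-2,t_0]$, and put $Q_k=|\nabla u_k|^2+T_k/k$. Then on $X\times[t_0-1,t_0]$,
\[
T_k\le C,\qquad Q_k\le C/k,\qquad\Box Q_k\le C-\tfrac12|\Ric|^2 ,
\]
with $C$ independent of $k$ and $t_0$.
\end{lemma}

\begin{proof}
We have $|u_k|\le C/k$. The bisectional curvature of $k^{-1}\om_\FS$ is at most $2k$. So, where $T_k>0$, the parabolic Schwarz lemma gives
\begin{equation}\label{schwarz}
\Box T_k\le T_k+2kT_k^2-|\nabla T_k|^2/T_k,\qquad\Box\log T_k\le1+2kT_k .
\end{equation}
These inequalities hold for every $k$, without the hypothesis on $u-v$.

Let $[t_1,t_1+1/k]\subset[t_0-2,t_0]$, and consider $\log(k(t-t_1)T_k)-3ku_k$ on this interval. At its maximum,
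\[
0\le(t-t_1)^{-1}+Ck-kT_k,
\]
so $k(t-t_1)T_k\le C$ there. As $ku_k$ is bounded, the same bound holds everywhere on the interval. Thus $T_k\le C$ for $t\ge t_0-2+1/k$.

For these times, combine \eqref{schwarz} with the Bochner formula
\[
\Box|\nabla u_k|^2=|\nabla u_k|^2-|\nabla\nabla u_k|^2-|dd^cu_k|^2+2\operatorname{Re}(\nabla T_k\cdot\bar\nabla u_k).
\]
This gives
\begin{equation}\label{boch}
\Box Q_k\le-|dd^cu_k|^2+Ck|\nabla u_k|^2+C .
\end{equation}
Also $\Box u_k^2\le C/k-2|\nabla u_k|^2$. So for a large constant $C'$ and $t_1\geq t_0-2+1/k$,
\[
\Box\big(k(t-t_1)Q_k+C'ku_k^2\big)\le C\quad\text{on }[t_1,t_1+1/k].
\]
The maximum principle gives $Q_k\le C/k$ at time $t_1+1/k$. Insert this in \eqref{boch}, and use $|\Ric|^2\le2|dd^cu_k|^2+C$.
\end{proof}

\begin{lemma}\label{berg}
Uniformly in $k$, on $X$,
\begin{equation}\label{dyadic}
\chi_k\le C\chi_{2k},\qquad i\partial(v_{2k}-v_k)\wedge\bar\partial(v_{2k}-v_k)\le Ck^{-1}\chi_{2k}.
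\end{equation}
Moreover, there is $C_*\geq 1$ such that, on $Y^\circ$,
\begin{equation}\label{limit}
\chi\le C_*\om_B,\qquad\chi_k\le C_*\om_B,\qquad i\partial(v-v_k)\wedge\bar\partial(v-v_k)\le Ck^{-1}\om_B .
\end{equation}
\end{lemma}

\begin{proof}
Let $(s_i)$ and $(s'_l)$ be the orthonormal bases at levels $k$ and $2k$. For any matrix $(c_{ij})$ we have, pointwise,
\[
\Big|\sum_{i,j} c_{ij}s_is_j\Big|^2\le P_k\sum_j\Big|\sum_ic_{ij}s_i\Big|^2 .
\]
Integration shows that the multiplication map has operator norm at most $(2^mA_0)^{1/2}$. The same bound holds for its transpose $\mathsf M$, which satisfies $(s_is_j)=\mathsf M(s'_l)$.

On the image of $\Phi_{2k}$,
\[
|\mathsf MZ|^2/|Z|^2=P_k^2/P_{2k}=e^{2k(v_k-v_{2k})}\ge A_0^{-3}.
\]
Let $Z$ be a unit vector representing a point of this image, and let $W\perp Z$. The $(1,0)$-derivative of $\log(|\mathsf MZ|^2/|Z|^2)$ along $W$ has modulus at most $|\mathsf MW|/|\mathsf MZ|\le C|W|$. The Levi form of $\log|\mathsf MZ|^2$ on $W$ is at most $|\mathsf MW|^2/|\mathsf MZ|^2\le C|W|^2$. Pulling back by $\Phi_{2k}$ gives \eqref{dyadic}.

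For fixed $k$, Lemma~\ref{small} gives $\chi_k\le C\om(t)$ for all large $t$, because $u\to v$ uniformly. Also $\chi\le C\om(t)$. By Proposition~\ref{pot}, $\om(t)\to\om_B$ as currents. This proves the first two inequalities in \eqref{limit}. The third follows by summing the gradient bound in \eqref{dyadic} over $k,2k,4k,\dots$.
\end{proof}

Fix $(x_0,t_0)$ with $t_0\ge1$. Let $d\nu_t=K\om^n$, $t<t_0$, be the conjugate heat kernel probability measures based there. They tend to the Dirac mass at $x_0$ as $t\to t_0$, and
\begin{equation}\label{dual}
\frac d{dt}\int h\,d\nu_t=\int\Box h\,d\nu_t=\int\partial_th\,d\nu_t-\int h\,\Delta K\,\om^n .
\end{equation}

\begin{lemma}\label{heat}
For $0<t_0-t\le1$,
\[
\int|\nabla\log K|^2d\nu_t\le\frac C{t_0-t},\qquad K\le\frac{e^{Ct_0}}{(t_0-t)^{n}} .
\]
For $0<\tau\le\frac12$,
\[
\int_{t_0-2\tau}^{t_0-\tau}\int|dd^cK|\,\om^n\,dt\le C .
\]
\end{lemma}

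\begin{proof}
Let
\[
\mathcal F=\int(R+|\nabla\log K|^2)\,d\nu_t=\int(R-\Delta\log K)\,d\nu_t .
\]
Perelman's formula, written for the normalized flow, gives
\[
\mathcal F'\ge\mathcal F+\int|\Ric-dd^c\log K|^2d\nu_t\ge\mathcal F+\mathcal F^2/n .
\]
Since $\mathcal F$ is finite for all $t<t_0$, this forces $\mathcal F\le n/(t_0-t)$. The first bound follows, as $R\geq -C$.

Integrating the same inequality, and using $\mathcal F\ge-C$, we get
\[
\int_{t_0-2\tau}^{t_0-\tau}\int|\Ric-dd^c\log K|^2d\nu_t\,dt\le C/\tau .
\]
By \eqref{evol}, \eqref{dual} and (K1), $\int_{t_0-1}^{t_0}\int|\Ric|^2d\nu_t\,dt\le C$. The third bound now follows from the Cauchy--Schwarz inequality and
\[
|dd^cK|/K\le|dd^c\log K|+|\nabla\log K|^2 .
\]

For the second bound, let $g(s)$, $s=(e^t-1)/2$, be the Riemannian metric of $e^t\om(t)$. It is a Ricci flow with scalar curvature at least $-C/(1+s)$. Put
\[
\mathfrak m(s)=\inf_{0<\varsigma\le2(1+s)}\boldsymbol\mu(g(s),\varsigma),
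\]
which is bounded for $s\le1$. For $s\geq1$, define $s'$ by $1+s'=(1+s)/2$. Monotonicity gives
\[
\boldsymbol\mu(g(s),\varsigma)\ge\boldsymbol\mu(g(s'),\varsigma+s-s'),\qquad \varsigma+s-s'\le5(1+s').
\]
For $\varsigma_2\ge\varsigma_1$, the definition of $\boldsymbol\mu$ gives
\[
\boldsymbol\mu(g,\varsigma_2)\ge\boldsymbol\mu(g,\varsigma_1)+(\varsigma_2-\varsigma_1)\min R_g-n\log(\varsigma_2/\varsigma_1).
\]
Hence $\mathfrak m(s)\ge\mathfrak m(s')-C$. Iterating, $\mathfrak m(s)\ge-C\log(2+s)$. Now apply (K6) and rescale.
\end{proof}

\section{From the Ricci potential to the scalar curvature}\label{s:key}

\begin{proposition}\label{key}
Let $\delta_0=\min(1/4,1/k_0)$. Suppose that $t_0\ge3$, that $t_0^2e^{-t_0}\le\delta\le\delta_0$, and that
\[
|u-v|\le\delta\quad\text{on }X\times[t_0-3,t_0].
\]
Then, for every $x_0\in X$,
\[
|q(x_0,t_0)|+\int_{t_0-1/2}^{t_0}\int|\Ric+\Pi|^2d\nu_t\,dt\le Ct_0^2\delta .
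\]
\end{proposition}

\begin{proof}
Fix a multiple $k$ of $k_0$ with $1/\delta\le k\le2/\delta$. Then Lemma~\ref{small} applies. Write
\[
\av h=\int_{t_0-1}^{t_0-\delta}\int_Xh\,d\nu_t\,dt,\qquad\zeta=t-t_0+1\in[0,1].
\]
Since $\log(1/\delta)\le t_0$, Lemma~\ref{heat} gives
\begin{equation}\label{Kav}
\av{|\nabla\log K|^2+|dd^cK|/K}\le Ct_0,\qquad\nu_t\le e^{Ct_0}\Omega\quad(t_0-1\le t\le t_0-\delta).
\end{equation}
We have $q=\partial_t(u-v)$, so \eqref{dual} gives
\begin{equation}\label{qav}
|\av q|+|\av{\zeta q}|\le Ct_0\delta .
\end{equation}
The current $\om_B$ has bounded potentials, so it puts no mass on $X\setminus X^\circ$. Thus $\Box(u-v)=\tr\om_B-m$ in the sense of distributions on $X$, with integrable right side. Therefore
\begin{equation}\label{trav}
|\av{\tr\om_B-m}|+|\av{\zeta(\tr\om_B-m)}|\le C\delta .
\end{equation}

\medskip
\emph{Step 1: a preliminary bound.} Integrate the inequality for $\Box Q_k$ in Lemma~\ref{small}. For $0<\tau\le1$ this gives the first estimate below, and \eqref{evol} then gives the second:
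\begin{equation}\label{short}
\int_{t_0-\tau}^{t_0}\int|\Ric|^2d\nu_t\,dt\le C(\tau+\delta),\qquad
\Big|q(x_0,t_0)-\int q\,d\nu_{t_0-\tau}\Big|\le C(\tau+\delta).
\end{equation}
By \eqref{dual} and Lemma~\ref{heat}, for $\tau\le\frac12$,
\[
\Big|\int_{t_0-2\tau}^{t_0-\tau}\int q\,d\nu_t\,dt\Big|\le C\delta .
\]
Taking $\tau=\delta^{1/2}$ gives $|q(x_0,t_0)|\le C\delta^{1/2}$. The same argument applies at every base point in $X\times[t_0-1,t_0]$. Hence
\begin{equation}\label{crude}
q^2\le C\delta\quad\text{on }X\times[t_0-1,t_0].
\end{equation}

\medskip
\emph{Step 2: the set where $\om_B$ is large.} This step is an integrated form of the trace and determinant comparison in \cite{TWY}.

Let $b_1,\dots,b_m$ be the nonzero eigenvalues of $\om_B$ with respect to $\om$ on $X^\circ$. Since $e^{\alpha\la}$ is integrable, \eqref{Kav} lets us fix a constant $N$ such that $\La:=Nt_0$ satisfies $\av{\one_{\{\la\ge\La\}}}\le\delta$. Define the closed subset of space-time
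\[
E=\{\la\ge\La\}\cup\{\tr\om_B\ge2m\}.
\]
We claim that
\begin{equation}\label{entropy}
\Big\langle\one_{E^c}\sum_i(b_i-1)^2+\one_E(1+\tr\om_B)\Big\rangle\le C\delta .
\end{equation}

On $\{\la\le5\La\}$, put $\xi_0=\rho-5\La(C_0\log I+C_3\la)$. Here $C_3$ is so large that
\[
-10C_3\La\la\le\xi_0\le-\tfrac52C_3\La\la .
\]
By Proposition~\ref{fibre}, $\om_0+dd^c\xi_0\ge-C_4\La\chi$ on this set, for some $C_4>0$. The function $\xi=\max(\xi_0,-10C_3\La^2)$ equals $\xi_0$ where $\la\le\La$, and it is constant where $4\La\le\la\le5\La$. Extend it to $X$ by that constant. Then $|\xi|\le Ct_0^2$, and
\[
\Xi=\om_0+C_4\La\chi+dd^c\xi
\]
is a positive current on $X$. On $\{\la<\La\}$ it is smooth and restricts to $\om_y$ on the fibres.

By Proposition~\ref{pot}, $|\dot\vp|\le|u-v|+|\vp-v|\le C\delta$. So \eqref{evol} gives $|\av{\ep\tr\om_0-r}|\le C\delta$. Also $\ep\Delta\xi=-\Box(\ep\xi)-\ep\xi$, and $|\ep\xi|\leq C\delta$. Hence
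\begin{equation}\label{Xi}
|\av{\ep\tr\Xi-r}|\le C\delta .
\end{equation}

By (K2), $\prod b_i=e^{v-u}\,\om_V^r/(\ep\om_y)^r$, where $\om_V=\om|_{X_y}$. Therefore, on $\{\la<\La\}$,
\[
-\sum\log b_i\le\delta+\ep\tr_{\om_V}\om_y-r\le\delta+\ep\tr\Xi-r .
\]
Since $\Xi\ge0$ everywhere, we obtain the inequality of measures
\begin{multline*}
\one_{\{\la<\La\}}\sum(b_i-1-\log b_i)+\one_{\{\la\ge\La\}}(1+\tr\om_B)\\
\le(\tr\om_B-m)+(\ep\tr\Xi-r)+\delta+(n+1)\one_{\{\la\ge\La\}} .
\end{multline*}
Applying $\av{\cdot}$ to the right side gives at most $C\delta$, by \eqref{trav} and \eqref{Xi}. The sum $\sum(b_i-1-\log b_i)$ is at least $c\sum(b_i-1)^2$ if $\sum b_i<2m$. It is at least $c(1+\sum b_i)$ otherwise. This proves \eqref{entropy}.

\medskip
\emph{Step 3: truncation of $\om_B$.} We construct a smooth time-dependent real $1$-form $\Gamma$ on $X$ such that
\[
\gamma:=\chi_k+d\Gamma,\qquad\Gamma':=d^c(v-v_k)-\Gamma
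\]
satisfy
\begin{equation}\label{trunc}
\gamma=\om_B\ \text{on }E^c,\qquad|\Gamma|^2\le C\delta,\qquad
\av{|\Gamma'|^2}\le C\delta^2,\qquad\av{\zeta\one_E|\gamma|^2}\le Ct_0^2\delta .
\end{equation}
The closed $2$-form $\gamma$ need not have type $(1,1)$ on $E$.

Let $J$ be an integer to be chosen. Put
\[
h_j=v_{2^jk}-v_{2^{j-1}k}\quad(1\le j<J),\qquad h_J=v-v_{2^{J-1}k},
\]
so that $\sum h_j=v-v_k$. Let $A_1=2mC_*$. Fix smooth cutoffs $g$ and $\vartheta$ with values in $[0,1]$ such that
\[
g=1\text{ on }[0,2A_1],\quad g=0\text{ on }[3A_1,\infty),\qquad
\vartheta=1\text{ on }(-\infty,0],\quad\vartheta=0\text{ on }[1,\infty).
\]
Define
\[
g_j=g(T_{2^jk})\quad(j<J),\qquad g_J=g(\tr\om_B)\,\vartheta(\la-\La),\qquad\Gamma=\sum_{j=1}^Jg_j\,d^ch_j .
\]
The form $\Gamma$ is smooth on $X$. On the open set $E^c$ all the $g_j$ equal $1$, by \eqref{limit}. So $\gamma=\om_B$ and $\Gamma'=0$ there.

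Lemma~\ref{berg} gives $|\nabla h_j|^2\le C2^{-j}\delta\tr\om_B$ on $X^\circ$. Hence $|\Gamma'|^2\le C\delta\one_E\tr\om_B$, and \eqref{entropy} gives the bound for $\Gamma'$.

On the support of $g_j$, Lemma~\ref{berg} gives $|\nabla h_j|^2\le C2^{-j}\delta$ and $|dd^ch_j|\le C$. Hence $|\Gamma|^2\le C\delta$, and
\[
|\gamma|^2\le CJ^2+CJ\delta\sum_{j=1}^J2^{-j}|\nabla g_j|^2 .
\]
Since $\av{\one_E}\le C\delta$, it remains to show that, for a suitable $J\le Ct_0$,
\begin{equation}\label{cap}
\av{\zeta|\nabla g_j|^2}\le C2^j\qquad(1\le j\le J).
\end{equation}

\emph{The case $j<J$.} Fix a smooth convex function $\Psi$ with $0\le\Psi'\le1$, with $\Psi=0$ on $(-\infty,\log A_1]$, and with $\Psi''>0$ on $[\log2A_1,\log3A_1]$. The smooth function $z=\Psi(\log T_{2^jk})$ vanishes on $E^c$. By \eqref{schwarz} and \eqref{limit}, almost everywhere,
\[
0\le z\le C\one_E\tr\om_B,\qquad\Box z\le C2^jk\,\one_E(1+\tr\om_B)-c|\nabla g_j|^2 .
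\]
As $\zeta(t_0-1)=0$ and $z\ge0$, \eqref{dual} gives $\av{\zeta\Box z}\ge-\av z$. By \eqref{entropy},
\[
\av{\zeta|\nabla g_j|^2}\le C2^jk\delta\le C2^j .
\]

\emph{The case $j=J$.} The function $g_J$ does not depend on $J$. So it suffices to prove the crude bound
\begin{equation}\label{last}
\av{|\nabla g_J|^2}\le e^{Ct_0}
\end{equation}
and then take the least $J$ with $2^J\ge e^{Ct_0}$.

By (K2), \eqref{loj} and \eqref{I}, $\om_B^m\le e^{C\la}\chi^m$. Together with \eqref{limit}, this gives
\[
c\chi\le\om_B\le e^{C\la}\chi\quad\text{on }Y^\circ .
\]
Also $|\nabla\la|_\chi^2\le Ce^\la$. Since $\Ric(\om_B)\ge-\om_B$, the Chern--Lu formula for $\pi:(Y^\circ,\om_B)\to\mathbb P^m$ gives
\[
\Delta_{\om_B}\tr_{\om_B}\chi\ge|\nabla d\pi|^2-C .
\]
Multiply by the compactly supported function $\vartheta(\la-\La-1)$ and integrate by parts. We get
\[
\int_{\{\la\le\La+1\}}|\nabla d\pi|^2\om_B^m\le Ce^\La .
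\]
The tensor $\nabla d\pi$ is the difference of the Levi-Civita connections of $\chi$ and $\om_B$. Also $f_*\Omega\le C\om_B^m$. Therefore
\[
\int_{\{\la\le\La+1\}}|\nabla^\chi\om_B|_\chi^2\,\Omega\le e^{Ct_0}.
\]
On $X$, the Schwarz lemma and (K1) give $\Box\tr\chi\le C-|\nabla dF|^2$, so $\av{|\nabla dF|^2}\le C$. Since $|dF|$ is bounded, the chain rule gives
\[
|\nabla\tr\om_B|\le e^{C\la}|\nabla dF|+C|\nabla^\chi\om_B|_\chi,\qquad|\nabla\la|^2\le Ce^\la .
\]
Together with $\nu_t\le e^{Ct_0}\Omega$, these estimates prove \eqref{last}. This completes the proof of \eqref{trunc}.

\medskip
\emph{Step 4: $\beta$ is close to $\gamma$.} For real $2$-forms, define
\[
\cB(\eta,\eta')\,\om^n=n(n-1)\,\eta\wedge\eta'\wedge\om^{n-2}.
\]
If $\eta$ has type $(1,1)$, then $\cB(\eta,\eta)=(\tr\eta)^2-|\eta|^2$. Hence, for any real $2$-form,
\begin{equation}\label{HR}
|\eta|^2\le-\cB(\eta,\eta)+(\tr\eta^{1,1})^2+C|\eta^{2,0}|^2 .
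\end{equation}
Suppose that $\varpi$ is a smooth $1$-form with $|\varpi|^2\le C\delta$, and that $\eta'$ is smooth and closed. Stokes' theorem and \eqref{Kav} give
\begin{equation}\label{stokes}
|\av{\zeta\cB(d\varpi,\eta')}|\le C\av{\zeta|\nabla\log K||\varpi||\eta'|}\le C(t_0\delta)^{1/2}\av{\zeta|\eta'|^2}^{1/2}.
\end{equation}

From now on let
\[
\eta=\beta-\gamma=d(d^cu_k-\Gamma).
\]
By Lemma~\ref{small} and \eqref{trunc}, $|d^cu_k-\Gamma|^2\le C\delta$. On $E^c$, the form $\eta$ has type $(1,1)$ and trace $q-\sum(b_i-1)$. On $E$, we have $|\tr\eta^{1,1}|+|\eta^{2,0}|\le C(1+|\gamma|)$, because $\beta$ has type $(1,1)$ and bounded trace. So \eqref{crude}, \eqref{entropy} and \eqref{trunc} give
\[
\av{\zeta\big((\tr\eta^{1,1})^2+|\eta^{2,0}|^2\big)}\le Ct_0^2\delta .
\]
Combine this with \eqref{HR}, and with \eqref{stokes} for $d\varpi=\eta'=\eta$. After absorbing, we get
\begin{equation}\label{eta}
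\av{\zeta|\eta|^2}\le Ct_0^2\delta .
\end{equation}

On $E^c$ we have $|\gamma-\Pi|^2=\sum(b_i-1)^2$. Hence $\av{\zeta|\beta-\Pi|^2}\le Ct_0^2\delta$. Together with \eqref{short} for $\tau=\delta$, this proves the Ricci estimate in the proposition.

\medskip
\emph{Step 5: the scalar curvature.} Since $\beta=\chi_k+dd^cu_k$,
\[
\cB(\beta,\beta)-\cB(\gamma,\gamma)=2\cB(\eta,\chi_k)+2\cB(\eta,dd^cu_k)-\cB(\eta,\eta).
\]
Multiply by $\zeta$ and apply $\av{\cdot}$. The last two terms contribute $O(t_0^2\delta)$, by \eqref{stokes} and \eqref{eta}.

For the first term, use $d^cu_k-\Gamma=d^c(u-v)+\Gamma'$. The function $v$ is quasi-psh on $X$, so it lies in $W^{1,1}(X)$. We may therefore integrate by parts:
\[
\int K\eta\wedge\chi_k\wedge\om^{n-2}=\int\big((u-v)\,dd^cK-dK\wedge\Gamma'\big)\wedge\chi_k\wedge\om^{n-2}.
\]
Since $|\chi_k|\le C$, \eqref{Kav} and \eqref{trunc} give
\[
|\av{\zeta\cB(\eta,\chi_k)}|\le C\delta\av{|dd^cK|/K}+C\av{|\nabla\log K|^2}^{1/2}\av{|\Gamma'|^2}^{1/2}\le Ct_0\delta .
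\]

On $E^c$ we have $\cB(\gamma,\gamma)=\sum_{i\ne j}b_ib_j$. Expanding about $b_i=1$, we get
\begin{multline*}
\big|\cB(\gamma,\gamma)-m(m-1)-2(m-1)(\tr\om_B-m)\big|\\
\le C\one_{E^c}\sum(b_i-1)^2+C\one_E(1+\tr\om_B+|\gamma|^2).
\end{multline*}
By \eqref{trav}, \eqref{entropy} and \eqref{trunc}, we conclude that
\begin{equation}\label{sigma2}
\big|\av{\zeta\big(\cB(\beta,\beta)-m(m-1)\big)}\big|\le Ct_0^2\delta .
\end{equation}

Finally, $\tr\beta=m+q$. So \eqref{evol} becomes
\[
\Box q=\tr\beta-|\beta|^2=\cB(\beta,\beta)-m(m-1)-(2m-1)q-q^2 .
\]
By \eqref{sigma2}, \eqref{qav} and \eqref{crude}, $|\av{\zeta\Box q}|\le Ct_0^2\delta$. By \eqref{dual},
\[
(1-\delta)\int q\,d\nu_{t_0-\delta}=\av q+\av{\zeta\Box q}=O(t_0^2\delta).
\]
Now \eqref{short} with $\tau=\delta$ gives $|q(x_0,t_0)|\le Ct_0^2\delta$.
\end{proof}

\section{Proof of Theorem \ref{main}}

For $t_0\geq3$, put
\[
\delta(t_0)=\max\Big(t_0^2e^{-t_0},\ \sup_{X\times[t_0-3,t_0]}|u-v|\Big).
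\]
Since $u\to v$ uniformly, there is $t_*\ge5$ with $\delta(t_0)\le\delta_0$ for all $t_0\ge t_*$. Given $T\ge t_*$, let
\[
M=1+\max_{1\le t\le T}t^{-6}e^t\|q(t)\|_{C^0(X)} .
\]
For $2\le t\le T$, take $s=M^{-1/2}t^{-2}$ in \eqref{interp}. This gives
\begin{equation}\label{final}
\|u(t)-v\|_{C^0(X)}\le CM^{1/2}t^4e^{-t}.
\end{equation}
Proposition~\ref{key} then gives
\[
\|q(t_0)\|_{C^0(X)}\le Ct_0^2\,\delta(t_0)\le CM^{1/2}t_0^6e^{-t_0}\qquad(t_*\le t_0\le T).
\]
Thus $M\le C+CM^{1/2}$, with $C$ independent of $T$. So $M\le C$, which proves (a).

Part (b) follows from Proposition~\ref{pot} and \eqref{final}. Part (c) follows from Proposition~\ref{key} for $t_0\geq t_*$, because $\delta(t_0)\le Ct_0^4e^{-t_0}$. For $t_0\le t_*$ it holds because the flow is smooth. \qed

\begin{thebibliography}{99}

\bibitem{Ba} R.~H.~Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

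\bibitem{BM} S.~Bando and T.~Mabuchi, \emph{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math. \textbf{10} (1987), 11--40.

\bibitem{BCS} M.~Braun, Y.-J.~Choi and G.~Schumacher, \emph{K\"ahler forms for families of Calabi--Yau manifolds}, arXiv:1702.07886.

\bibitem{DGG} E.~Di~Nezza, V.~Guedj and H.~Guenancia, \emph{Families of singular K\"ahler--Einstein metrics}, J. Eur. Math. Soc. \textbf{25} (2023); arXiv:2003.08178.

\bibitem{HLT} H.-J.~Hein, M.-C.~Lee and V.~Tosatti, \emph{Collapsing immortal K\"ahler--Ricci flows}, arXiv:2405.04208.

\bibitem{J} W.~Jian, \emph{Convergence of scalar curvature of K\"ahler--Ricci flow on manifolds of positive Kodaira dimension}, arXiv:1805.07884.

\bibitem{K} W.~Kong, \emph{Higher-order Ricci estimates along immortal K\"ahler--Ricci flows}, arXiv:2603.24380.

\bibitem{LTZ} M.-C.~Lee, V.~Tosatti and J.~Zhang, \emph{Gromov--Hausdorff limits of immortal K\"ahler--Ricci flows}, arXiv:2602.19913.

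\bibitem{Li} Y.~Li, \emph{Uniform Skoda integrability and Calabi--Yau degeneration}, arXiv:2006.16961.

\bibitem{LT} Y.~Li and V.~Tosatti, \emph{Diameter bounds for degenerating Calabi--Yau metrics}, arXiv:2006.13068.

\bibitem{P} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{ST1} J.~Song and G.~Tian, \emph{Canonical measures and K\"ahler--Ricci flow}, J. Amer. Math. Soc. \textbf{25} (2012), 303--353.

\bibitem{ST2} J.~Song and G.~Tian, \emph{Bounding scalar curvature for global solutions of the K\"ahler--Ricci flow}, Amer. J. Math. \textbf{138} (2016), 683--695.

\bibitem{TWY} V.~Tosatti, B.~Weinkove and X.~Yang, \emph{The K\"ahler--Ricci flow, Ricci-flat metrics and collapsing limits}, Amer. J. Math. \textbf{140} (2018), 653--698.

\bibitem{ZZ} L.~Zhang and Z.~L.~Zhang, \emph{Convergence of scalar curvature of long time K\"ahler--Ricci flow on K\"ahler manifold}, arXiv:2606.17402.

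\bibitem{Z} Z.~Zhang, \emph{Scalar curvature bound for K\"ahler--Ricci flows over minimal manifolds of general type}, Int. Math. Res. Not. (2009), 3901--3912.

\end{thebibliography}

\end{document}
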